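\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf #1}}
\newcommand{\proofend}{\hfill$\Box$\par\smallskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\scalp}[2]{\langle#1,#2\rangle}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}

\title{On the existence of aperiodic convex polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A polytope in $\R^d$ is \emph{aperiodic} if its congruent copies, mirror
images included, tile $\R^d$ but never periodically. No convex polygon is
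aperiodic. In $\R^3$, the convex biprism of Schmitt, Conway, and Danzer
has only nonperiodic tilings if mirror images are forbidden, but it tiles
periodically once they are allowed.

We prove that aperiodic convex polytopes exist in every dimension
$d\ge 4$. For $d=4$ our example has $10$ facets. Every tiling by it contains
tiles in infinitely many orientations. Thus $d=3$ is the only dimension in
which the existence of an aperiodic convex polytope remains open.
\end{abstract}

\section{Introduction}

A polytope $P\subset\R^d$ is \emph{space-filling} if $\R^d$ is a union of
congruent copies of $P$ with disjoint interiors. Reflected copies are allowed,
and the copies need not meet face to face. Such a tiling is \emph{periodic} if
its symmetry group has a compact fundamental domain. By Bieberbach's theorem,
this is the same as invariance under $d$ linearly independent translations.
A space-filling polytope with no periodic tiling is called \emph{aperiodic}
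(or a \emph{weakly aperiodic monotile} \cite{hat}).

We ask in which dimensions an aperiodic polytope can be \emph{convex}.
Our starting point is the work of Matou\v{s}ek and Safernov\'a \cite{MS} on
$k$-reptile tetrahedra, continued by Kyn\v{c}l and Pat\'akov\'a \cite{KP}.
Reptile simplices are space-filling, and both papers point to the harder
problem of describing all space-filling simplices \cite{Senechal}. That problem
belongs to the study of space-filling convex polytopes, which grew out of
Hilbert's 18th problem \cite{GS}. The known space-filling tetrahedra all tile
periodically. It matters for any attempt at a classification whether convexity
alone guarantees this.

In two settings it does. A convex body that tiles by translations also admits
a lattice tiling, by the theorem of Venkov and McMullen \cite{McMullen}. For
$d=2$, Rao's computer-assisted classification of pentagons \cite{Rao}
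completes the proof that every convex polygon that tiles has a periodic tiling.

Without convexity, aperiodic tiles are now known in several forms. There is the
planar ``hat'' \cite{hat}, there are translational tiles in high dimensions
\cite{GT} and in dimension three \cite{OAI}, and a strongly aperiodic solid in
$\R^3$ was announced in \cite{Tsiokos}. None of these is convex. Convex
examples are known in the hyperbolic plane; see \cite{Maiti}.

The closest earlier result is the biprism of Schmitt, Conway, and Danzer
\cite{Danzer,Radin}, a convex polytope in $\R^3$. Its copies form corrugated
layers, and each layer is turned against the previous one by an irrational
multiple of $\pi$. However, a reflected layer undoes the turn, so the biprism
has periodic tilings when mirror images are admitted \cite{ST}. We have found no
convex aperiodic polytope in the literature, in any Euclidean dimension.

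Our result is the following.

\begin{theorem}\label{t:main}
For every $d\ge4$ there is a space-filling convex polytope $P\subset\R^d$ such
that every tiling of $\R^d$ by congruent copies of $P$ contains infinitely many
tiles no two of which are translates of each other. In particular, $P$ is
aperiodic.

The polytope $P$ has rational vertices and $2^{d-2}+2d-2$ facets. For $d=4$,
it has $10$ facets.
\end{theorem}

We take the idea of twisted layers from the biprism. There are two ways
in which a stack of such layers can close up periodically, and both have to be
prevented.

First, the surface between two layers is a cylinder, so the upper layer can
always be reflected along the rulings. We do not forbid this. Instead, we let
successive twists take place about different axes of a three-dimensional space.
No choice of reflections then makes them cancel. Non-commuting rotations
also drive the substitution tiling of Conway and Radin \cite{CR}.

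Second, a zigzag surface is centrally symmetric, so a layer fits against its
own image under a point reflection. We use a surface whose crests and valleys
run in different directions, and which still allows both adjacent layers to be
cut into copies of one convex polytope.

We need not describe all tilings by $P$. It is enough to find, for each tile,
one neighbor that is twisted against it. For this we add up dihedral angles
around a face of codimension two, as in \cite[Lemma~3.2]{MS}.

\heading{Open problems. } Theorem~\ref{t:main} leaves the case $d=3$ open.
Our polytopes are not simplices, and we do not settle the conjecture of
\cite{MS} on the number of pieces of a reptile simplex. We expect that the
phenomenon found here does not occur for simplices.

\begin{conj} Every space-filling simplex admits a periodic tiling.
\end{conj}

We also do not know whether an aperiodic convex polytope can be a reptile, or
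whether a convex polytope can exclude every symmetry of infinite order.

\section{Preliminaries}

\heading{Tilings and generic points. }
A face of dimension $d-1$ of a $d$-polytope is a \emph{facet}, and a face of
dimension $d-2$ is a \emph{ridge}. Two sets with the same affine hull
\emph{overlap} if their relative interiors intersect.

A tiling by congruent polytopes is locally finite, as one sees by comparing
volumes. Consequently, a periodic tiling has only finitely many tiles up to
translation.

Let $G$ be a face of a tile. A point $x$ in the relative interior of $G$ is
\emph{generic} if, for every face $G'$ of a tile with $x\in G'$, the affine hull
of $G'$ contains $G$. The nongeneric points of $G$ lie in finitely many
proper affine subspaces of the affine hull of $G$. Looking at the tiles around
a generic point, we get the following.

\begin{observation}\label{o:generic}
\begin{enumerate}
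\item[\rm(i)] Let $x$ be a generic point of a ridge $R$. Each tile containing
$x$ has $x$ in the relative interior of a ridge overlapping $R$, or of a facet.
Assign to it the dihedral angle at that ridge in the first case, and the angle
$\pi$ in the second. These angles add up to $2\pi$.
\item[\rm(ii)] A facet $F$ of a tile is covered by the facets of other tiles that
overlap $F$. These facets have pairwise disjoint relative interiors.
\end{enumerate}
\end{observation}

We call a ridge of a tile \emph{locked} if no $(d-2)$-dimensional piece of it
lies in the relative interior of a facet of another tile.

\heading{On chains of unit vectors. }
For the rest of the paper, $m\ge2$ is an even integer and
$$
\gamma=\frac{2m}{m^2+1},\qquad
\gamma'=\sqrt{1-\gamma^2}=\frac{m^2-1}{m^2+1}.
$$
The proof of the next lemma is the reduction modulo a prime that is
commonly used to exhibit free groups of rotations; it goes back to
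\'Swierczkowski \cite{Sw}.

\begin{lemma}\label{l:chain}
\begin{enumerate}
\item[\rm(i)] There are unit vectors $a_n\in\R^3$, $n\in\Z$, with
$\scalp{a_n}{a_{n+1}}=0$ and $\scalp{a_n}{a_{n+2}}=\gamma$ for all $n$.
\item[\rm(ii)] Every sequence $a_0,a_1,\ldots$ of unit vectors in $\R^3$ with
$\scalp{a_n}{a_{n+1}}=0$ and $|\scalp{a_n}{a_{n+2}}|=\gamma$ for all $n$ has
infinitely many distinct terms.
\end{enumerate}
\end{lemma}

\heading{Proof. } Consider the two orthogonal matrices
$$
A_\pm=\begin{pmatrix}0&\gamma&\pm\gamma'\\ 1&0&0\\ 0&\pm\gamma'&-\gamma
\end{pmatrix}.
$$
For (i), let $a_n$ be the first column of $A_+^n$.

For (ii), we change the signs of the $a_n$ one after another so that
$\scalp{a_n}{a_{n+2}}=\gamma$. Put $b_n=a_n\times a_{n+1}$, and let $M_n$ be the
orthogonal matrix with columns $a_n,a_{n+1},b_n$. With a sign depending on $n$,
we have
$$
a_{n+2}=\gamma a_n\pm\gamma' b_n,\qquad b_{n+1}=\pm\gamma' a_n-\gamma b_n .
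$$
In other words, $M_{n+1}=M_nA_\pm$. If there were only finitely many distinct
$a_n$, then two of the $M_n$ would coincide, and a nonempty product of matrices
$A_\pm$ would be the identity.

Write $\alpha=2m$, $\beta=m^2-1$, $q=m^2+1$, and let $p$ be a prime dividing $q$.
Then $p$ is odd, it divides neither $\alpha$ nor $\beta$, and
$\beta^2\equiv-\alpha^2\pmod p$. For $\sigma=\pm1$, let
$w_\sigma=(\alpha,0,\sigma\beta)^T$. The matrices $qA_\sigma$ are integral, and
modulo $p$ we have
$$
qA_\sigma w_\tau\equiv\sigma\tau\,\frac{\beta^2}{\alpha}\,w_\sigma
\qquad(\sigma,\tau=\pm1).
$$
Hence every product of $j\ge1$ matrices $qA_\pm$ is nonzero modulo $p$. So it
cannot equal $q^jI$.
\proofend

\section{The proof}

We fix $d\ge4$ and put $r=d-4$. For $d=4$, all variables $y_i$ below are absent,
and the reader may wish to follow that case first.

The polytope depends on $\gamma$ and on a rational number $\eps>0$. We first
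choose $m$ large enough in terms of $d$, so that $\gamma$ is small, and then
$\eps$ small enough in terms of $d$ and $\gamma$. We write $o(1)$ for a
quantity that tends to $0$ as $\gamma,\eps\to0$, with $d$ fixed.

\heading{The polytope. }
A \emph{frame} in $\R^d$ consists of a point $o$ and unit vectors
$\bu,\bt,\bc,\by_1,\ldots,\by_r,\bz$ that are pairwise orthogonal, with the one
exception
$$
\scalp\bu\bt=\gamma .
$$
The \emph{coordinates} of a point $x$ in this frame are $u=\scalp{\bu}{x-o}$,
$t=\scalp{\bt}{x-o}$, and so on. The \emph{tile of the frame} is the set
defined by
\begin{equation}\label{e:walls}
|c|\le\tfrac12,\qquad |t|\le\tfrac12,\qquad
|y_i|\le\tfrac12\ \ (1\le i\le r),\qquad |u|+\gamma c\le\tfrac12,
\end{equation}
\begin{equation}\label{e:roof}
\eps\Bigl(|c-\gamma t|+3\sum_{i}|y_i|\Bigr)\ \le\ z\ \le\
1-\eps\Bigl(|u|+\gamma c+3\sum_{i}|y_i|\Bigr).
\end{equation}
This is a convex polytope. Any two frames differ by a unique isometry, so the
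tiles of all frames are exactly the congruent copies of a single polytope
$P$. Since $\gamma'$ is rational, there is a rational frame, and we may take $P$
with rational vertices.

The $2d-2$ facets given by (\ref{e:walls}) are the \emph{walls}. We speak of
$c$-walls, $t$-walls, $y$-walls, and the two \emph{slanted walls}
$\pm u+\gamma c=\frac12$. The lower bound in (\ref{e:roof}) gives $2^{r+1}$
\emph{floors}, one for each choice of the signs of $c-\gamma t,y_1,\ldots,y_r$.
The upper bound gives $2^{r+1}$ \emph{roofs}, one for each choice of the signs of
$u,y_1,\ldots,y_r$. No roof meets a floor. Altogether there are
$2^{d-2}+2d-2$ facets.

\begin{lemma}[A layered tiling]\label{l:exist}
The polytope $P$ is space-filling.
\end{lemma}

\heading{Proof. } Let $\varphi\colon\R\to[-\frac12,\frac12]$ be the continuous
zigzag function with $\varphi(s)=(-1)^j(s-j)$ for $|s-j|\le\frac12$, $j\in\Z$.
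Thus $|\varphi(s)|$ is the distance of $s$ from $\Z$. Write the points of $\R^d$
as $(\xi,\eta,\zeta)\in\R^3\times\R^r\times\R$. Take the vectors $a_n$ from
Lemma~\ref{l:chain}(i), put $s_n=\scalp{a_n}{\xi}$, and define
$$
f_n(\xi,\eta)=\bigl|\varphi(s_n)-\gamma\varphi(s_{n-1})\bigr|
+3\sum_{i=1}^r\bigl|\varphi(\eta_i-\tfrac n2)\bigr|,\qquad
h=1-\tfrac{\eps}{2}(1+3r).
$$
The functions $f_n$ are uniformly bounded. So, for small $\eps$, the
\emph{layers}
$$
L_n=\{\,nh+\eps f_n\le\zeta\le(n+1)h+\eps f_{n+1}\,\},\qquad n\in\Z,
$$
tile $\R^d$.

We cut $L_n$ into cells indexed by integers $j,k,l,l_1,\ldots,l_r$. The cell is
given by $|s_{n-1}-j|\le\frac12$, $|s_n-k|\le\frac12$,
$|\eta_i-\frac n2-l_i|\le\frac12$, and
$$
l+(-1)^l\gamma\varphi(s_n)\ \le\ s_{n+1}\ \le\
l+1+(-1)^{l+1}\gamma\varphi(s_n).
$$
These cells tile $L_n$. For one cell, consider the affine functions
\begin{gather*}
u=(-1)^{j+l}(s_{n+1}-l-\tfrac12),\qquad t=(-1)^{j+l}(s_{n-1}-j),\qquad
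c=(-1)^{k+l}(s_n-k),\\
y_i=\eta_i-\tfrac n2-l_i,\qquad z=\zeta-nh .
\end{gather*}
They are the coordinates in a frame, because $u$ and $t$ carry the same sign
factor. The inequalities defining the cell become (\ref{e:walls}). On the cell,
$$
\varphi(s_{n-1})=(-1)^lt,\qquad \varphi(s_n)=(-1)^lc,\qquad
\varphi(s_{n+1})=(-1)^l(\tfrac12-|u|),
$$
and therefore
$$
f_n=|c-\gamma t|+3\sum_i|y_i|,\qquad
f_{n+1}=\tfrac12-|u|-\gamma c+3\sum_i(\tfrac12-|y_i|).
$$
So the inequalities defining $L_n$ become (\ref{e:roof}), and the cell is
congruent to $P$.
\proofend

From now on, we consider an arbitrary tiling of $\R^d$ by congruent copies of
$P$.

\heading{The dihedral angles. }
A ridge between two roofs or between two floors is a \emph{crease}. There are
three kinds: a \emph{spine} lies between two roofs, in the hyperplane $u=0$; a
\emph{keel} lies between two floors, in $c=\gamma t$; and a \emph{$y$-crease}
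lies in a hyperplane $y_i=0$. Further, an \emph{eave} is a ridge between a roof
and a slanted wall, and a \emph{sill} is a ridge between a floor and a
$c$-wall.

A roof has outer normal $\eps g+\bz$, and a floor has outer normal $\eps g-\bz$,
where
$$
g=\sigma\bu+\gamma\bc+3\sum_i\tau_i\by_i\ \ \mbox{(roof)},\qquad
g=\sigma(\bc-\gamma\bt)+3\sum_i\tau_i\by_i\ \ \mbox{(floor)},
$$
and $\sigma,\tau_i=\pm1$. The dihedral angle at a crease between facets with
vectors $g$ and $g'$ is $\pi-\eps\|g-g'\|+O(\eps^2)$. Here $\|g-g'\|=2$ for a
spine, and $\|g-g'\|=6$ for a $y$-crease.

The dihedral angle between a roof or floor and an adjacent wall with outer unit
normal $\nu$ is $\frac\pi2+\lambda\eps+O(\eps^2)$, where $\lambda=\scalp g\nu$.
We call $\lambda$ the \emph{excess} of the ridge. Its values are as follows.
\begin{center}
\begin{tabular}{l|cccc}
 & $c$-wall & $t$-wall & slanted wall & $y$-wall\\ \hline
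roof & $\pm\gamma$ & $\pm\gamma$ & $\sqrt{1+\gamma^2}$ (eave) & $3$\\
floor & $1$ (sill) & $\pm\gamma$ & between $-2\gamma$ and $2\gamma$ & $3$
\end{tabular}
\end{center}
The angle between two adjacent walls is $\frac\pi2+o(1)$, and it does not depend
on $\eps$. We assign the excess $0$ to such a ridge.

\begin{lemma}[Tiles around a ridge]\label{l:fans}
\begin{enumerate}
\item[\rm(i)] All creases and all eaves are locked.
\item[\rm(ii)] Every ridge of another tile that overlaps a spine is a sill.
\item[\rm(iii)] Every ridge of another tile that overlaps a $y$-crease lies
between a $y$-wall and a roof or floor.
\end{enumerate}
\end{lemma}

\heading{Proof. } We apply Observation~\ref{o:generic}(i) at a generic point of
the piece of the ridge in question. Every angle that occurs is close to
$\frac\pi2$ or to $\pi$, so only finitely many equations among the angles are
possible. For small $\eps$, such an equation can hold only if the
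coefficients of $\eps$ on its two sides agree.

(i) If a ridge is not locked, then its angle, alone or together with further
angles, adds up to $\pi$. The angle at a crease is slightly smaller than $\pi$,
and no angle is small enough to fill the gap. For an eave we would need exactly
one further ridge, of excess $-\sqrt{1+\gamma^2}$. But all excesses are at least
$-2\gamma$.

(ii), (iii) At a crease, the other tiles fill an angle slightly larger than
$\pi$. So there are exactly two of them, both with angles close to
$\frac\pi2$. Their excesses add up to $2$ at a spine and to $6$ at a $y$-crease.
Each excess is $1$, $\sqrt{1+\gamma^2}$, $3$, or at most $2\gamma$ in absolute
value. Since $\gamma$ is small and positive, the only possibilities are $2=1+1$
and $6=3+3$.
\proofend

The following is read off from (\ref{e:walls}) and (\ref{e:roof}).

\begin{observation}\label{o:box}
As $\gamma,\eps\to0$, the polytope $P$ tends to a unit cube, and each of its
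facets $F$ tends to a rectangular box of dimension $d-1$. The affine hull of each
ridge contained in $F$ tends to the affine hull of a facet of this box.

For a wall, all sides of the box have length $1$. For a roof, the sides in the
directions $\bu,\by_1,\ldots,\by_r$ have length $\frac12$. For a floor, the sides
in the directions $\bc,\by_1,\ldots,\by_r$ have length $\frac12$. The remaining
two sides have length $1$.
\end{observation}

In particular, by comparing volumes, each tile meets at most $M$ other tiles,
where $M$ depends only on $d$.

\heading{Finding a twisted neighbor. }
Let $T$ be a tile with a chosen frame. Let $F$ be its roof with
$u,y_1,\ldots,y_r\ge0$, and let $H$ be the hyperplane containing $F$. The roof
$F$ contains one spine, one eave, and $r$ $y$-creases. The next lemma is the main
geometric step.

\begin{lemma}[A floor on the roof]\label{l:cover}
Some tile $T'$ has a floor $F'$ overlapping $F$ with the following properties.
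\begin{enumerate}
\item[\rm(a)] The sill of $F'$ has the same affine hull as the spine of $F$.
\item[\rm(b)] The $r$ ridges between $F'$ and $y$-walls have the same affine hulls
as the $r$ $y$-creases of $F$, in some order.
\item[\rm(c)] The keel of $F'$ has the same affine hull as the eave of $F$.
\end{enumerate}
\end{lemma}

\heading{Proof. } Let $G$ be the face of $F$ given by $u=y_1=\cdots=y_r=0$. It is
a parallelogram close to a unit square. Let $x$ be a generic point of $G$, and
let $C\subset H$ be the tangent cone of $F$ at $x$. This cone is bounded by the
spine and the $y$-creases of $F$. Its solid angle, as a fraction of the full
angle in $H$, is $2^{-r-1}+o(1)$.

\smallskip
\emph{Step 1: one facet of another tile has tangent cone exactly $C$ at $x$.}
By Observation~\ref{o:generic}(ii), the cone $C$ is covered by tangent cones $C'$
at $x$ of facets of other tiles. Each of these cones overlaps $C$, and they do
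not overlap each other.

Every such $C'$ is contained in $C$. Otherwise its relative interior would
contain points both inside and outside $C$, and hence a $(d-2)$-dimensional piece
of the boundary of $C$. This is impossible, since creases are locked.

Since $x$ is generic, the affine hull of every ridge bounding $C'$ contains $G$.
So the inner normals of these ridges, taken in $H$, lie in a space of dimension
$r+1$. By Observation~\ref{o:box}, each of them is close to an inner normal of a
rectangular box. Opposite normals of the box cannot both occur, since the
corresponding ridges are disjoint. Thus at most $r+1$ normals of the box occur,
and they are mutually orthogonal. It follows that the solid angle of $C'$ is at
least $2^{-r-1}-o(1)$.

Two such cones do not fit into $C$. So there is just one, and it equals $C$.

\smallskip
Let $F'$ be the facet found in Step~1 and $T'$ its tile. Then $F'$ has a
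two-dimensional face $G'\ni x$ in the plane of $G$, and the $r+1$ ridges of $F'$
through $G'$ overlap the creases of $F$. By Lemma~\ref{l:fans}(ii), the ridge
overlapping the spine is a sill, so $F'$ is a floor or a $c$-wall. By
Lemma~\ref{l:fans}(iii), each of the other $r$ ridges lies between a $y$-wall and
a roof or floor. Hence either $F'$ is a floor satisfying (a) and (b), or $r=0$
and $F'$ is a $c$-wall.

\smallskip
\emph{Step 2: we may assume that $G\cap G'$ contains a disk of radius
$\rho=\frac1{10M}$.}
As $x$ varies, at most $M$ tiles $T'$ arise, and their faces $G'$ cover $G$. For
one of them, the convex set $G\cap G'$ has area at least $\frac1{2M}$. Its
perimeter is at most $5$, and the inradius of a planar convex set is at least its
area divided by its perimeter. We fix this tile $T'$, and we let $x_0$ be the
center of the disk. Note that $\rho$ depends only on $d$.

\smallskip
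\emph{Step 3: $F'$ is a floor and satisfies (c).}
Modulo the plane of $G$, the cone $C$ is generated by unit vectors
$e_0,e_1,\ldots,e_r$ orthogonal to $G$. We number them so that
$e_1,\ldots,e_r$ are parallel to the spine. They are orthonormal up to $o(1)$.
Consider the segments
$$
x'+\sum_{i=1}^r s_ie_i+se_0,\qquad 0<s<\tfrac34,
$$
one for each $x'\in G$ with $\|x'-x_0\|<\rho/2$ and each choice of
$s_1,\ldots,s_r\in(\frac18,\frac38)$. They fill an open subset of $H$.

Both $F$ and $F'$ are close to boxes, they have the same tangent cone along $G$
and $G'$, and both $G$ and $G'$ contain the disk. So Observation~\ref{o:box}
gives the following.
\begin{itemize}
\item Each segment starts in the relative interior of $F$ and leaves it through
the eave, at $s=\frac12+o(1)$.
\item If $F'$ is a $c$-wall, then each segment lies entirely in the relative
interior of $F'$.
\item If $F'$ is a floor, then each segment starts in the relative interior of
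$F'$ and leaves it through the keel, at $s=\frac12+o(1)$.
\end{itemize}
If $F'$ were a $c$-wall, then a $(d-2)$-dimensional piece of the eave would lie in
its relative interior. This contradicts Lemma~\ref{l:fans}(i), so $F'$ is a floor.

Suppose that some segment leaves $F$ and $F'$ at different points. Then the same
happens, in the same order, for all nearby segments. So a $(d-2)$-dimensional
piece of the eave lies in the relative interior of $F'$, or such a piece of the
keel lies in the relative interior of $F$. Both are excluded by
Lemma~\ref{l:fans}(i). Thus the exit points agree for all segments, which gives
(c).
\proofend

\begin{lemma}[The forced twist]\label{l:twist}
For every tile $T$ and every frame of $T$, there is a tile $T'$ with a frame
satisfying
$$
\bc'=\pm\bu,\qquad \bt'=\pm\bc,\qquad \by_i'=\by_i\ \ (1\le i\le r),\qquad
\bz'=\bz .
$$
\end{lemma}

\heading{Proof. } Take $T'$ and $F'$ from Lemma~\ref{l:cover}. Permuting the
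$y$-coordinates and changing their signs are symmetries of $P$. So we can choose
a frame of $T'$ in which $F'$ is the floor with
$$
\sigma(c'-\gamma t')\ge0,\qquad y_1',\ldots,y_r'\le0
$$
for some $\sigma=\pm1$, and in which the wall $y_i'=-\frac12$ meets $H$ along
$y_i=0$.

We compare $T'$ with a model copy $T''$ of $P$, which need not belong to the
tiling. Its frame has the coordinates
$$
c''=\sigma(\tfrac12-u),\qquad t''=\sigma c,\qquad y_i''=y_i-\tfrac12,\qquad
z''=z-h,
$$
with $h$ as in the proof of Lemma~\ref{l:exist}. For $\bu''$ we take a unit
vector in the span of $\bu,\bt,\bc$ with $\scalp{\bu''}{\bc''}=0$ and
$\scalp{\bu''}{\bt''}=\gamma$.

Let $F''$ be the floor of $T''$ with $\sigma(c''-\gamma t'')\ge0$ and all
$y_i''\le0$. Its hyperplane has the equation
$$
z-h=\eps\Bigl(\tfrac12-u-\gamma c+3\sum_i(\tfrac12-y_i)\Bigr),
$$
and this is the equation of $H$. Both $T'$ and $T''$ lie on the side of $H$
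opposite to $T$. Inside $H$, the sill of $F''$, its ridges on the $y$-walls, and
its keel bound $F''$ by the half-spaces
\begin{equation}\label{e:half}
u\ge0,\qquad y_i\ge0\ \ (1\le i\le r),\qquad u+\gamma c\le\tfrac12,
\end{equation}
respectively. By Lemma~\ref{l:cover}, and because $F'$ overlaps $F$, the
corresponding ridges of $F'$ bound $F'$ by the same half-spaces.

Therefore the isometry taking the frame of $T''$ to the frame of $T'$ preserves
$H$, each side of $H$, and each of the half-spaces (\ref{e:half}). Its linear
part fixes the normal of $H$ and the $r+2$ normals, inside $H$, of these
half-spaces. As $\gamma\ne0$, these $r+3$ vectors span the same space as
$\bu,\bc,\by_1,\ldots,\by_r,\bz$. So the linear part fixes the latter vectors as
well, and we obtain $\bc'=\bc''=-\sigma\bu$, $\bt'=\bt''=\sigma\bc$,
$\by_i'=\by_i$, and $\bz'=\bz$.
\proofend

\heading{Excluding periodic tilings. }
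We start with any tile $T_0$ and any frame of it. Applying Lemma~\ref{l:twist}
repeatedly, we get tiles $T_0,T_1,T_2,\ldots$ with frames that all have the same
vectors $\by_1,\ldots,\by_r,\bz$. Their remaining vectors $\bu_n,\bt_n,\bc_n$
thus lie in one three-dimensional space, and they satisfy
$$
\bc_{n+1}=\pm\bu_n,\qquad \bt_{n+1}=\pm\bc_n .
$$
Consequently,
$$
\scalp{\bc_n}{\bc_{n+1}}=\pm\scalp{\bc_n}{\bu_n}=0,\qquad
\scalp{\bc_n}{\bc_{n+2}}=\pm\scalp{\bt_{n+1}}{\bu_{n+1}}=\pm\gamma .
$$
By Lemma~\ref{l:chain}(ii), there are infinitely many distinct vectors $\bc_n$.

Each $\bc_n$ is a unit normal of a facet of $T_n$. Tiles that are translates of
each other have the same finite set of facet normals. Hence the $T_n$ fall into
infinitely many translation classes, and in particular, the tiling is not
periodic. Together with Lemma~\ref{l:exist}, this proves Theorem~\ref{t:main}.
\proofend

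\heading{Remark. } With $a_n$ chosen as in the proof of Lemma~\ref{l:chain}(i),
the tiling from Lemma~\ref{l:exist} is invariant under an isometry taking each
layer to the next. So $P$, like the biprism, is not strongly aperiodic.

The proof also shows where the fourth dimension enters. For layers in $\R^3$,
the vectors $a_n$ would lie in a plane. A chain of unit vectors in the plane with
a prescribed angle between consecutive terms can always return after two steps.
An aperiodic convex polytope in $\R^3$ thus seems to require another mechanism.

\end{document}
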